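\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title{Optimal-Depth Sorting Networks Have at Most $21\log_2 n$ Layers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the optimal depth $T(n)$ of a sorting network on $n$ inputs is at most $21\log_2 n$ for all sufficiently large $n$. Bundala et al.\ determined $T(n)$ for $11\leq n\leq16$, and only $T(17)$ has been settled since. For large $n$, the best published upper bound we know of is $1830\log_2 n$. We show that repeatedly splitting the channels by random matchings brings every Boolean input close to one of a few vectors. We use this to reduce all inputs to a small number of sorted lists, which a second network then sorts. We also prove $T(2m-1)\geq T(m)+2$ for $m\geq2$. This raises the tabulated lower bounds for $25\leq n\leq32$ and gives a computer-free proof of Parberry's bound $T(9)\geq7$.
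\end{abstract}

\section{Introduction}

A sorting network sorts by a sequence of compare-and-exchange operations that is fixed before the input is seen. Operations on disjoint pairs of channels can be performed together, so the parallel running time is the number of layers, or depth. We study the smallest possible depth $T(n)$ for $n$ inputs. Logarithms are to base~$2$.

Exact values are known only for small $n$. Knuth~\cite{Knuth} gives them for $n\leq8$, and Parberry~\cite{Parberry} obtained $T(9)=T(10)=7$ on a supercomputer. Bundala, Codish, Cruz-Filipe, Schneider-Kamp and Z\'avodn\'y~\cite{BCCSZ} settled $11\leq n\leq16$ by classifying two-layer prefixes and running a SAT solver. Ehlers and M\"uller~\cite{EM} extended this approach to $T(17)=10$. Later work has improved the upper bounds for particular $n$; see Wang~\cite{Wang}.

For large $n$, Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} proved that $T(n)=O(\log n)$, and the question is the constant. Paterson~\cite{Paterson} obtained about $6100$, and Chv\'atal's account~\cite{Chvatal} of a later construction by the same three authors gives $1830$. From below, Yao~\cite{Yao} obtained about $2.41$ and Kahale et al.~\cite{KLMPSS} about $3.27$. Leighton and Plaxton~\cite{LP} showed that depth about $7.44\log n$ suffices to sort \emph{most} inputs.

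In this paper we sort all inputs in depth $21\log n$. The construction has three ingredients.

\begin{description}
\item[Splitting.] Pair off the channels, separate the minima from the maxima, and recurse on both halves. On random inputs, most of the resulting groups become almost constant. This is the effect used in~\cite{LP}, and known in coding theory as polarization~\cite{Arikan}. We show that random pairings produce it on \emph{every} input, at a cost of $11.82$ layers per halving of the error.
\item[Lines.] The groups soon become too small and must be recombined. The AKS network routes misplaced values back to their proper positions. We instead let the channels fall apart into independent lists, called lines, each of which is sorted on its own. Recombining costs about $4.43$ layers per halving, and leaves only $n^{\varepsilon}$ lines.
\item[Few inputs.] A few sorted lines can hold few vectors, so a union bound allows them to be treated as random inputs. We sort any such family in depth $4.7\log n$.
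\end{description}

The pairings are chosen by the probabilistic method, but the result is an ordinary sorting network that never errs. The only computer-assisted ingredient of the upper bound is a published estimate of Mondelli, Hassani and Urbanke~\cite{MHU}. Before the construction, we give a short argument on two-layer prefixes that carries the lower bounds of~\cite{BCCSZ,EM} to larger $n$.

\section{Preliminaries on sorting networks}

A \emph{comparator network} is a sequence of layers, each a set of comparators on disjoint pairs of channels. A comparator $(i,j)$ with $i<j$ puts the smaller of its values on channel $i$ and the larger on channel $j$. The network is a \emph{sorting network} if its output is always sorted. Table~\ref{tab:bounds} lists the published bounds on $T(n)$.

\begin{table}[ht]
\centering\small
\begin{tabular}{|r|c|c|c|c|c|c|c|c|}
\hline
$n$ & 11,12 & 13--16 & 17 & 18--20 & 21--24 & 25--28 & 29--32 & large\\ \hline
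$T(n)\leq$ & 8 & 9 & 10 & 11 & 12 & 13 & 14 & $1830\log n$\\ \hline
$T(n)\geq$ & 8 & 9 & 10 & 10 & 10 & 10 & 10 & $(3.27-o(1))\log n$\\ \hline
\end{tabular}
\caption{Previously published bounds, from~\cite{Wang,Chvatal,KLMPSS}.}
\label{tab:bounds}
\end{table}

By the zero-one principle~\cite{Knuth}, an upper bound needs to be checked only on Boolean inputs. We allow comparators to point either way and channels to be reordered, since such networks can be untangled at no cost~\cite[Exercise~5.3.4.16]{Knuth}. We also allow extra channels holding the constant $1$. Regarded as $+\infty$, these values follow routes that do not depend on the input, so they can be deleted afterwards. We use three further standard facts.
\begin{enumerate}
\item[(F1)] A comparator network does not increase Hamming distances. Indeed, it is monotone and preserves the number of ones, so changing one input bit changes one output bit.
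\item[(F2)] Two sorted lists of length at most $2^m$ can be merged in $m+1$ layers~\cite{Batcher}.
\item[(F3)] A vector that is sorted outside some unknown stretch of $m\geq2$ consecutive channels can be sorted in $O(\log m)$ layers. Apply~\cite{AKS} to blocks of $2m$ channels, and again to the blocks shifted by $m$.
\end{enumerate}
We write $h$ for the binary entropy function, and $H(\cdot,\cdot,\cdot)$ for the entropy of a distribution on three points.

\section{Lower bounds from two-layer prefixes}

Fixing inputs to $\pm\infty$ is a classical way to obtain smaller networks~\cite{Knuth}. A suitable choice removes two whole layers.

\begin{theorem}\label{thm:lower}
For $m\geq2$ we have $T(2m-1)\geq T(m)+2$.
\end{theorem}
\begin{proof}
Take a sorting network on $2m-1$ channels. Its depth $d$ is at least $T(3)=3$. For each of the first two layers, partition the channels into $m-1$ pairs and a singleton, so that every comparator of the layer is one of the pairs. Any $t$ parts of the first partition contain at least $2t-1$ channels, and hence meet at least $t$ parts of the second. By Hall's theorem, some set $S$ of $m$ channels contains exactly one channel from every part of both partitions.

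Give the channels of $S$ arbitrary finite values. For each first-layer comparator $(i,j)$ with $j\in S$, give $i$ the value $-\infty$. Give all other channels $+\infty$. The first layer moves nothing, so neither of the first two layers compares two finite values. The routes of the infinite values do not depend on the finite ones. Deleting them leaves a sorting network on $m$ inputs of depth at most $d-2$.
\end{proof}

The values $T(5)=5$, $T(13)=9$ and $T(17)=10$ give the following.

\begin{corollary}
$T(9)\geq7$, $T(25)\geq11$ and $T(33)\geq12$.
\end{corollary}

\section{Splitting networks}

\begin{definition}
Let $N\geq2^L$ be a power of two. A \emph{splitting network} of depth $L$ on $N$ channels has a \emph{pool} $P_w$ for each binary word $w$ of length at most $L$. The pool of the empty word consists of all channels. For $|w|<L$, layer $|w|+1$ pairs off the channels of $P_w$. The minimum outputs form $P_{w0}$, and the maximum outputs form $P_{w1}$. Pools with $|w|=L$ are \emph{final}. The \emph{level} of $P_w$ is the number of ones in $w$.
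\end{definition}

In a \emph{random} splitting network, the channels of each pool are assigned to the inputs of its comparators by an independent uniform bijection. In this section, $o(1)$ refers to $N\to\infty$ at fixed depth. We study fixed, sparse and arbitrary inputs in turn.

\subsection{Fixed inputs}

Define increasing bijections of $[0,1]$ by $F_{\emptyset}(p)=p$, $F_{w0}=2F_w-F_w^2$ and $F_{w1}=F_w^2$. Their average over the words of a given length is $p$. The number of pairs of zeros in a random pairing has variance $O(N)$, so Chebyshev's inequality, applied layer by layer, gives the next lemma.

\begin{lemma}\label{lem:fixed}
Fix an input with a fraction $p$ of zeros. With probability $1-o(1)$, every pool $P_w$ of a random splitting network has a fraction $F_w(p)+o(1)$ of zeros. The estimates are uniform in the input.
\end{lemma}

For a uniformly random word $w$, let $Z_i=F_{w_1\ldots w_i}(p)$. This is the polarization process of the binary erasure channel. It is shown in~\cite[Section~III, Lemma~6 and the proof of Theorem~2]{MHU} that for each $\zeta>0$, uniformly in $p$,
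\begin{equation}\label{eq:mhu}
\Pr[\zeta\leq Z_i\leq1-\zeta]=O(2^{-i/3.639}).
\end{equation}
Put $\mu=3.64$. The first part of the next lemma is of a kind familiar in polar coding (compare~\cite{WD}); we include its proof.

\begin{lemma}\label{lem:polar}
There is $\sigma>0$ such that the following holds for large $L$. Let $\xi=2^{-2^{\sigma L}}$ and $\rho=2^{-L/\mu}$. For $|w|=L$, let $J_w$ be the interval $\{p:\xi\leq F_w(p)\leq1-\xi\}$.
\begin{enumerate}
\item[(a)] Every $p$ lies in at most $\rho2^L$ of the intervals $J_w$.
\item[(b)] The words can be partitioned into at most $L$ ordered classes with the following property. For every $p$, each class consists of words with $F_w(p)>1-\xi$, then at most $4\rho2^L$ \emph{middle} words, then words with $F_w(p)<\xi$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take $\sigma$ small, then $m\geq2$ with $1-1/m\geq2^{-\sigma}$, and put $\zeta=2^{-m}$. Let $i\leq L+1$ be least such that $Z_i,\ldots,Z_L$ all avoid $[\zeta,1-\zeta]$. The process cannot jump across this interval. While it is below $\zeta$, a letter $1$ doubles $\log(1/Z)$, and a letter $0$ multiplies $\log(1/Z)$ by at least $2^{-\sigma}$. The situation above $1-\zeta$ is symmetric. Hence $p\in J_w$ forces one of the two letters to occur fewer than $2\sigma L$ times after time $i$. Also $i=0$ or $Z_{i-1}\in[\zeta,1-\zeta]$. By~\eqref{eq:mhu}, the probability that $p\in J_w$ is at most
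\[
\sum_{i\leq L+1}O\bigl(2^{-i/3.639}\,2^{-(L-i)}\,2^{h(2\sigma)L}\bigr),
\]
which is below $\rho$ for small $\sigma$ and large $L$.

(b) Class $0$ contains the words with $|J_w|\leq\rho$, and class $i\geq1$ those with $2^{i-1}\rho<|J_w|\leq2^i\rho$. Order each class by left endpoints. With $\ell=2^i\rho$, take as middle words those with left endpoint in $[p-\ell,p]$. For $i\geq1$, their intervals contain $p-\ell/2$ or $p$, and (a) applies. For $i=0$, each of their functions rises by at least $1/2$ on $[p-\rho,p+\rho]$, while the average of all $F_w$ rises by at most $2\rho$.
\end{proof}

\subsection{Sparse inputs}

A zero gains a level only by meeting another zero. The resulting weight $2^j$ for level $j$ is the one in Yao's lower bound~\cite{Yao}. Put $\delta=2^{-L^4}$.

\begin{definition}
A splitting network of depth $L$ is a \emph{sieve} if, for all $j$ and all $m\leq\delta N$, its final pools of level $j$ together receive at most $5\cdot2^{-j}m$ zeros from any input with $m$ zeros, and at most $5\cdot2^{-(L-j)}m$ ones from any input with $m$ ones.
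\end{definition}

\begin{lemma}\label{lem:sieve}
For large $L$, a random splitting network is a sieve with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Regard comparators as vertices and the wires between them as edges. For a set of $s$ vertices, $e$ specified output wires all enter the set with probability at most $(2^{L+1}s/N)^e$. There are at most $(2LN/s)^s$ such sets, each with $4^s$ subsets of output wires. So the probability that some set of $s\leq L\delta N$ vertices spans more than $(1+L^{-2})s$ edges is at most
\[
\sum_{1\leq s\leq L\delta N}\Bigl(L2^{L+4}(2^{L+1}s/N)^{1/L^2}\Bigr)^s.
\]
The bracket is at most $1/2$, and tends to $0$ for each fixed $s$. Hence the sum is $o(1)$. Assume that there is no such set.

Follow the $m$ zeros as tokens, and let $n_j$ of them reach level at least $j$. Consider the $s\leq Ln_j$ comparators entered by a token of level at least $j$. Exactly $M=\sum_{i>j}n_i$ of them are entered by two tokens. So $s+M$ token-carrying wires enter the set, and all but at most $n_j$ come from within it. Thus $s+M-n_j\leq(1+L^{-2})s$, which gives $M\leq(1+1/L)n_j$.

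For $S_j=\sum_{i\geq j}n_i$ we obtain $S_0\leq3m$ and $S_{j+1}\leq\frac12(1+\frac1{2L})S_j$. Therefore $n_j\leq3\exp(1/2)\,2^{-j}m\leq5\cdot2^{-j}m$. The argument for ones is symmetric.
\end{proof}

\subsection{Arbitrary inputs}

Suppose a pool has a fraction $p$ of zeros, and a fraction $d$ of its comparators receive two different bits. Its children have fractions $p\pm d/2$ of zeros. With $q=1-p$, put
\[
H=H(p-d/2,\,d,\,q-d/2),\qquad I=2h(p)-d-H.
\]
Here $H$ counts the possible outputs. The quantity $I\geq0$ is the mutual information of two paired bits, and measures how unlikely the pairing is. The next lemma says that a pairing either polarizes or is unlikely. Let $g(x)=(x(1-x))^{4/7}$.

\begin{lemma}\label{lem:ineq}
For $0<p<1$ and $0\leq d\leq2\min(p,q)$,
\[
\Bigl(\frac{H}{H+I}\Bigr)^{0.36}G^{0.64}\leq0.943,\qquad\text{where}\quad G=\frac{g(p+d/2)+g(p-d/2)}{2g(p)}.
\]
\end{lemma}
\begin{proof}
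We may assume $G>0$. Put $A=I/(H+I)$. By the inequality of arithmetic and geometric means, it suffices to prove
\begin{equation}\label{eq:goal}
0.36A+0.64(1-G)\geq0.057.
\end{equation}
Write $v=pq$, $\tau=1-4v=(q-p)^2$, $d=2vu$ and $c=1-u$.

\emph{A bound on $G$.} With $m=1-vu^2$ and $x=(q-p)u/m$, the binomial series gives
\[
G=m^{4/7}\,\frac{(1+x)^{4/7}+(1-x)^{4/7}}2\leq m^{4/7}\bigl(1-\tfrac6{49}x^2-\tfrac{85}{2401}x^4\bigr).
\]
Now use $m^{4/7}\leq1-\frac47vu^2-\frac6{49}v^2u^4$, $m^{-10/7}\geq1+\frac{10}7vu^2$ and $m^{-24/7}\geq1$ to obtain
\begin{equation}\label{eq:G}
1-G\geq\bigl(\tfrac47v+\tfrac6{49}\tau\bigr)u^2+\bigl(\tfrac6{49}v^2+\tfrac{60}{343}v\tau+\tfrac{85}{2401}\tau^2\bigr)u^4.
\end{equation}
The right side is concave in $\tau$, the coefficient of $\tau^2u^4$ being $-13/19208$. It is at least $\frac6{49}u^2$, which proves~\eqref{eq:goal} for $u\geq1$. Assume $u\leq1$.

\emph{A bound on $A$.} We have $I=h(p)-p\,h(qu)-q\,h(pu)$ and $h(p)=p\,h(q)+q\,h(p)$. Put $a_k=(p^{k-1}+q^{k-1})/k$. Expanding $\ln(1-x)$ gives
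\[
\omega:=\frac{h(p)\ln2}{v}=2+\sum_{k\geq2}a_k,\qquad
\frac{I\ln2}{v}=2(c+u\ln u)+\sum_{k\geq2}a_k\,c\Bigl(1-\frac{u+\cdots+u^{k-1}}{k-1}\Bigr).
\]
The multiplier of $a_k$ increases with $k$. It is $c^2$ for $k=2$ and $c^2(1+u/2)$ for $k=3$. Moreover $a_2=1/2$ and $c+u\ln u\geq c^2/2+c^3/6$. Since $H+I=2h(p)-2vu$, it follows that
\begin{equation}\label{eq:A}
A\geq c^2\kappa(u,\omega),\qquad\kappa(u,\omega)=\frac{(1+u/2)\,\omega-2/3-19u/12}{2\omega-2u\ln2}.
\end{equation}
As $2/3+19u/12>(1+u/2)u\ln2$, the function $\kappa$ is increasing and concave in $\omega$. The power series
\[
\omega=\frac4{1-\tau}\Bigl(\ln2-\sum_{k\geq1}\frac{\tau^k}{2k(2k-1)}\Bigr)
\]
has nonnegative coefficients, so $\omega\geq4\ln2+(4\ln2-2)\tau\geq2.77+0.77\tau$.

\emph{The endpoints.} Substitute this bound in~\eqref{eq:A}. Together with~\eqref{eq:G}, it gives a lower bound on the left side of~\eqref{eq:goal} that is concave in $\tau$. So we need only check $\tau=0$ and $\tau=1$. In both cases $\kappa$ increases with $u$. Using $u^4\geq\frac34u^2-\frac9{64}$, the lower bound is at least $\alpha(1-u)^2+0.095u^2-\beta$, with the following constants.
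\[
\begin{array}{c|c|c|c|c}
\tau&\text{range of }u&\alpha&\beta&\text{minimum is at least}\\ \hline
0&[0,1/2]&0.136&0.0007&0.05705\\
0&[1/2,1]&0.148&0.0007&0.05716\\
1&[0,1/2]&0.146&0.0032&0.05705\\
1&[1/2,1]&0.167&0.0032&0.05735
\end{array}
\]
The minimum is $(\alpha+0.095)/4-\beta$ on $[0,1/2]$, and $0.095\alpha/(\alpha+0.095)-\beta$ on $[1/2,1]$.
\end{proof}

A union bound over the vectors that can leave a layer also underlies the separators of~\cite{Chvatal}. We apply one at every pool and combine the results through Lemma~\ref{lem:ineq}. Put $r=2^{-1/11.82}$, so that $r>0.943$. Call a vector \emph{flat} if it is constant on each final pool.

\begin{theorem}\label{thm:flat}
There is an absolute constant $C$ with the following property. For every $K\geq1$ and every large power of two $N$, some splitting network of depth $K$ maps each input with a fraction $p$ of zeros to within Hamming distance
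\[
\bigl(Cr^K(p(1-p))^{0.7}+o(1)\bigr)N
\]
of a flat vector. The $o(1)$ term is uniform in the input.
\end{theorem}
\begin{proof}
An input determines numbers $p_w,d_w,H_w,I_w$ at the pools; call these its \emph{profile}. There are $N^{O(1)}$ profiles, with an exponent depending on $K$. Define $b_w=0$ for $|w|=K$, and $2b_w=I_w+b_{w0}+b_{w1}$ otherwise.

For a fixed vector on a pool of $2M$ channels, a random pairing produces a given value $d$ with probability
\[
\binom{M}{(p-d/2)M,\ dM,\ (q-d/2)M}2^{dM}\Big/\binom{2M}{2pM}\leq(2M+1)2^{-MI}.
\]
Fix a profile and a pool $P_w$ of size $2M$. At most $2^{MH_w}$ output vectors of its comparators agree with the profile. Each of them goes on to produce the profile at all descendants with probability at most $N^{O(1)}2^{-M(b_{w0}+b_{w1})}$. By a union bound, there is a network in which every input satisfies $b_{w0}+b_{w1}\leq H_w+N^{-1/2}$ for all $|w|<K$.

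The distance to the nearest flat vector is $N$ times the average of $\min(p_w,1-p_w)$ over the final pools. Real-valued profiles form a compact set on which all these quantities are continuous. It therefore suffices to bound this average under the exact constraints $b_{w0}+b_{w1}\leq H_w$.

Fix $\eta>0$ with $0.943(1+2\eta)\leq r$. Let $e_w$ be $b_w$ plus $\eta$ times the average of $h(p_{w'})$ over the final pools $P_{w'}$ below or equal to $P_w$. Then $2e_w=I_w+S$, where $S=e_{w0}+e_{w1}$. By concavity, the average below $w0$ is at most $h(p_{w0})\leq H_w$, and likewise for $w1$. Hence $S\leq(1+2\eta)H_w$. For $0<p_w<1$ this gives
\[
\frac S2\leq(1+2\eta)\,\frac{H_w}{H_w+I_w}\,e_w.
\]
Put $\Phi_w=e_w^{0.36}g(p_w)^{0.64}$. H\"older's inequality and Lemma~\ref{lem:ineq} yield
\[
\frac{\Phi_{w0}+\Phi_{w1}}2\leq\Bigl(\frac S2\Bigr)^{0.36}\Bigl(\frac{g(p_{w0})+g(p_{w1})}2\Bigr)^{0.64}\leq r\,\Phi_w.
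\]
If $p_w\in\{0,1\}$, both sides vanish. So the average of $\Phi_w$ over the final pools is at most $r^K\Phi_\emptyset$.

At the root, $e_\emptyset\leq(1+2\eta)h(p)$. As $0.36+0.64\cdot\frac47>0.7$, we get $\Phi_\emptyset=O((pq)^{0.7})$. At a final pool, $\Phi_w\geq\eta^{0.36}p_w(1-p_w)$. The theorem follows.
\end{proof}

\section{Reduction to few sorted lines}

Fix a large constant $L$, with $\delta,\xi,\rho$ as above, and put $B=2^{\lfloor L/4.43\rfloor}$.

\subsection{Tame lines}

A \emph{line} is an ordered list of channels. Given a power of two $N$, we pad the line with ones and cut it into \emph{segments} $S_1,S_2,\ldots$ of length $N$. In the analysis, we extend it by all-zero segments on the left and all-one segments on the right.

\begin{definition}
A vector on a line is \emph{$N$-tame} if there is an index $i$ such that, for every integer $d\geq1$, the segments $S_m$ with $m\leq i-d$ together contain at most $\delta N/\sqrt d$ ones, and those with $m\geq i+1+d$ together contain at most $\delta N/\sqrt d$ zeros.
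\end{definition}

We say that $S_{i-d}$ and $S_{i+1+d}$ are at \emph{distance} $d$. Nothing is required of $S_i$ and $S_{i+1}$.

A \emph{step} applies a sieve of depth $L$ to every segment, and then replaces the line by at most $2L(L+1)$ new lines. There is one for each choice of a parity, a class from Lemma~\ref{lem:polar}(b), and a level. It consists of the final pools of that class and level from all segments of that parity, ordered first by segment and then by the order of the class.

Call the output on a segment \emph{regular} if, for some $p$, it has at most $\delta^2N$ \emph{wrong} bits. These are the ones in pools with $F_w(p)>1-\xi$ and the zeros in pools with $F_w(p)<\xi$.

\begin{lemma}\label{lem:step}
If a line is $N$-tame and the output of a step is regular on every segment, then all new lines are $(N/B)$-tame.
\end{lemma}
\begin{proof}
Put $N'=N/B$, and consider a new line of level $j$. Each segment of its parity contributes the same number $\lambda N$ of channels, where $\lambda\leq\binom Lj2^{-L}$. By the binomial theorem,
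\begin{equation}\label{eq:binom}
4^{-j}\lambda\leq(5/8)^L\qquad\text{and}\qquad4^{-(L-j)}\lambda\leq(5/8)^L.
\end{equation}
Let $S$ be the one of $S_i,S_{i+1}$ with this parity, and let $p$ witness its regularity. The middle words for $p$ occupy a possibly empty stretch of at most $4\rho N\leq N'/2$ channels of the new line. Choose two consecutive new segments that cover this stretch and $N'/4$ channels on each side. We check tameness about these two segments.

A zero in a new segment at distance at least $d$ to the right lies at least $dN'/4$ channels beyond the stretch. If it comes from $S$, then it is a wrong bit and $d\leq B$. There are at most $\delta^2N\leq\delta N'/(2\sqrt d)$ such zeros.

Otherwise it comes from the $m$-th segment of the same parity after $S$, for some $m\geq1$. That segment is at distance at least $m$ in the old line. Its contribution lies within $2m\lambda N$ channels of the stretch, so $m\geq d/(8\lambda B)$. By tameness, all these segments together held at most $\delta N\sqrt{8\lambda B/d}$ zeros, and each held at most $\delta N$. By the sieve property and~\eqref{eq:binom}, they pass at most
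\[
5\cdot2^{-j}\,\delta N\sqrt{8\lambda B/d}\leq15\,(5/8)^{L/2}B^{3/2}\,\frac{\delta N'}{\sqrt d}\leq\frac{\delta N'}{2\sqrt d}
\]
zeros to the new line. The last inequality holds for large $L$, because $3/4.43<0.678<\log(8/5)$. The ones on the left are bounded symmetrically.
\end{proof}

\subsection{Making the steps regular}

\begin{lemma}\label{lem:round}
Let $N$ be large in terms of $K$, and apply the network of Theorem~\ref{thm:flat} to every segment of an $N$-tame line. The result is $N$-tame and within distance $C'r^KN$ of a flat vector, where $C'$ is absolute.
\end{lemma}
\begin{proof}
The number of zeros in each segment is unchanged, so tameness is preserved. Replacing all segments at distance at least $r^{-2K}$ by constants changes at most $2r^KN$ bits. To the remaining segments apply Theorem~\ref{thm:flat}. Their number is bounded in terms of $K$, so the $o(1)$ terms contribute at most $r^KN$.

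On either side, the $d$ segments with distance in $[d,2d)$ have an average fraction at most $d^{-3/2}$ of misplaced bits. By concavity, their terms $(p(1-p))^{0.7}$ sum to at most $d\cdot d^{-1.05}$. The sum of $d^{-0.05}$ over the powers of two converges, and $S_i,S_{i+1}$ add only two further terms.
\end{proof}

\begin{theorem}\label{thm:lines}
For every $\varepsilon>0$ and all large $n$, there is a network of depth $16.28\log n+O(1)$, on $n$ inputs and $O(n)$ constant channels, whose outputs are partitioned into at most $n^{\varepsilon}$ lines that are sorted on every input.
\end{theorem}
\begin{proof}
Choose a constant $t$ so large that $K=\lceil11.83\,t\log B\rceil$ satisfies $C'r^K\leq\delta^2B^{-t}/2$. A \emph{stage} applies Lemma~\ref{lem:round} to a line and then performs $t$ steps on the lines descending from it. We claim that, if $N$ exceeds a constant $N_0$, the sieves can be chosen so that every $N$-tame input yields only $(N/B^t)$-tame lines.

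Choose the sieves one step at a time. In a step, each old segment that contributes to a new line contributes at least a fraction $2^{-L}$ of its channels. So a new segment draws on at most $2^L+1$ old ones. Consequently any segment of the stage, of length $N_1\geq N/B^t$ say, depends on only a bounded number of the pools produced by Lemma~\ref{lem:round}. As the line ranges over all flat vectors, this segment receives only a bounded number of different contents. The bound depends on $L$ and $t$, but not on $N$ or $n$.

By Lemmas~\ref{lem:fixed} and~\ref{lem:sieve}, some sieve produces at most $(\xi+o(1))N_1\leq\delta^2N_1/2$ wrong bits on each of these contents. Use it on this segment. On an actual input, Lemma~\ref{lem:round} and (F1) place its output within distance $C'r^KN\leq\delta^2N_1/2$ of one arising from a flat vector. The output is therefore regular, and Lemma~\ref{lem:step} proves the claim.

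Start with one line consisting of a single segment of length $N\in[n,2n)$, which is trivially tame. Run stages on all lines in parallel while $N>N_0$. At the end, tameness allows no misplaced bit at distance greater than $N_0^2$. So $O(1)$ further layers sort every line, by (F3).

A stage lowers $\log N$ by $t\log B$. For large $L$ we have $L\leq4.44\log B$, so its depth is $K+tL\leq16.28\,t\log B$. This gives the stated depth. There are at most $\log(2n)/\log B$ steps, each multiplying the number of lines by at most $2L(L+1)$. For large $L$ this leaves at most $n^{\varepsilon}$ lines. The padding after the $k$-th step uses at most $2n(2L(L+1)/B)^k$ channels, which sums to $O(n)$.
\end{proof}

\section{Sorting small sets of inputs}

A Boolean vector with $k$ zeros is \emph{$\Delta$-sorted} if its channels up to $k-\Delta$ hold $0$ and those beyond $k+\Delta$ hold $1$. We reduce $\Delta$ in phases. The plan of ranking by a tournament and then merging across block boundaries follows Leighton and Plaxton~\cite{LP}. The saving comes from treating each channel at its own accuracy, so that the cost is governed by the average length of the intervals $J_w$.

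\begin{lemma}\label{lem:phase}
Fix an integer $R\geq1$. Let $\Delta$ be a large power of two, let $N=16\Delta$ divide $n$, and put $L=\lfloor\frac12\log N\rfloor$. Let $X\subseteq\{0,1\}^n$ be a set of $\Delta$-sorted vectors that contains all sorted vectors and satisfies $2n|X|<2^{2^{\sigma L}}$. Then some network of depth $L+L/\mu+O(1)$ makes every vector of $X$ $\Delta'$-sorted, where
\[
\Delta'=O\bigl(\Delta\,2^{-RL/((R+1)\mu)}\bigr).
\]
The implied constants depend only on $R$.
\end{lemma}
\begin{proof}
Cut the channels into segments of length $N$. We proceed in four parts.

\emph{1.\ Local windows.} Partition each segment at random into ordered blocks of $2^L$ channels, and apply a fixed splitting network of depth $L$ to each block. The channels of any pool depend on disjoint sets of inputs. So on independent inputs that are $0$ with probability $p$, output $w$ is $0$ with probability $F_w(p)$. Since $2^{2L}\leq N$, a sample of size $2^L$ with replacement has no repetition with probability at least $1/2$. Sampling without replacement therefore at most doubles any probability.

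Call $N\cdot J_w$ the \emph{local window} of output $w$. As $2\xi n|X|<1$, we can fix the partitions so that the following holds for all vectors of $X$. If a segment has $z$ zeros, each of its channels holds $1$ when $z$ is to the left of its window, and $0$ when $z$ is to the right.

By Lemma~\ref{lem:polar}(a), every point lies in at most $U=N2^{-L/\mu}$ windows of a segment. Counting zeros on the sorted inputs then shows that $z+O(U)$ of these windows have left endpoint at most $z$.

\emph{2.\ Columns.} Put $s=\lfloor L/((R+1)\mu)\rfloor-C_0$ for a constant $C_0$, and $W_j=N/2^{js}$ for $0\leq j\leq R$. Divide $[0,N)$ into \emph{$j$-cells} of length $W_j$, and assign each channel to the cell containing the left endpoint of its window. A channel has \emph{type} $j<R$ if its window has length in $(W_{j+1},W_j]$. The other channels are \emph{narrow}. A $j$-cell has at most $2^sU$ channels of type $j$, since each of their windows contains one of $2^s$ multiples of $W_{j+1}$.

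Choose powers of two $V_0,\ldots,V_{R-1}$ with $2^sU\leq V_0<2^{s+1}U$ and each $V_{j+1}/V_j$ a large constant. Since $W_R\geq2^{(R+1)C_0}2^sU$, we can then choose $C_0$ to make $W_R/V_{R-1}$ large. The implied constants in the rest of the construction do not depend on these choices.

For each $j<R$ and each $j$-cell, supplement its channels of type $j$ to exactly $V_j$ channels, using narrow ones from the first $R$-cell inside it. This is possible because an $R$-cell has $W_R-O(U)$ channels, of which at most $R2^sU$ are not narrow. Arrange the chosen channels in $V_j$ lists, called \emph{$j$-columns}, each with one channel from every $j$-cell.

The remaining channels are narrow. Of these, $\lambda z+O(V_{R-1})$ have left endpoint at most $z$, where $\lambda=1-\sum_{j<R}V_j/W_j\geq1/2$. The number $V_R=\lambda W_R$ is an integer, as $2^{Rs}$ divides every $V_j$ with $j<R$. Order these channels by left endpoints, cut them into consecutive groups of $V_R$, and form $V_R$ lists, the \emph{$R$-columns}, each with one channel from every group.

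For every $j\leq R$, the $i$-th entry of a $j$-column now has its window within $O(W_j)$ of $iW_j$. Concatenate the columns across the segments.

\emph{3.\ Sorting the columns.} Within a segment with $z$ zeros, a $j$-column has $z/W_j+O(1)$ zeros, and is sorted outside $O(1)$ consecutive entries. Sort each such part in $O(1)$ layers. For $j\geq1$, then merge the second half of every part with the first half of the next. This takes $js$ layers by (F2).

At most two segments are nonconstant. If there are two, they are adjacent, the first has at least $7N/8$ zeros, and the second has at most $N/8$. Thus the merges sort the whole column.

Let $k$ be the total number of zeros. A \emph{global window} of a channel is an interval such that, for all vectors of $X$, the channel holds $1$ when $k$ is to its left and $0$ when $k$ is to its right. A $j$-column has $k/W_j+O(1)$ zeros. So its $i$-th entry now has a global window $[iW_j-O(W_j),\,iW_j+O(W_j)]$. For $j=0$ this holds without merging.

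\emph{4.\ Insertion.} Coarse columns finish part~3 early, and we refine them while the finer ones are still being merged. Count time from the end of part~1. We claim that by time $(j+1)s+O(1)$, the channels from all columns of index at most $j$ have global windows of length $O(W_j)$, with only $O(V_j)$ of these windows meeting any interval of length $W_j$. This holds for $j=0$.

Assume the claim for $j<R$. The $(j+1)$-columns are also sorted by time $(j+1)s+O(1)$. For a channel $x$ covered by the claim, consider the positions in a $(j+1)$-column from the last whose window is entirely to the left of that of $x$, to the first whose window is entirely to its right. If there is no such position, stop at the end of the column. This range has $O(2^s)$ positions and meets the ranges of $O(V_j)$ other channels. As $V_{j+1}/V_j$ is large, we can greedily assign the channels to $(j+1)$-columns so that the ranges in each column are disjoint.

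Merge each $x$ into the entries $c_1\leq\cdots\leq c_m$ of its range, in $s+O(1)$ layers. Every inner output lies between two consecutive $c_i$. The choice of the range ensures $c_1\leq x\leq c_m$, so the extreme outputs are $c_1$ and $c_m$. The exception is at an end of the column, where the extreme output has a window $[0,O(W_{j+1})]$ or $[n-O(W_{j+1}),n]$. Thus every output has a window within $O(W_{j+1})$ of that of a column entry, and each entry accounts for at most two outputs. This proves the claim for $j+1$.

For $j=R$ the claim covers all channels. Order them by the left endpoints of their global windows. Every vector is then sorted outside $O(W_R)$ consecutive channels, and hence is $O(W_R)$-sorted. The depth is $L+(R+1)s+O(1)$, as required.
\end{proof}

\begin{theorem}\label{thm:few}
There is $\varepsilon>0$ such that, for all large $n$, every set $X\subseteq\{0,1\}^n$ with $|X|\leq2^{n^{\varepsilon}}$ is sorted by some network of depth at most $4.7\log n$.
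\end{theorem}
\begin{proof}
Let $\Delta$ be the least power of two that is at least $n$, and pad with ones to $16\Delta$ channels. All vectors are $\Delta$-sorted. Fix $\theta>0$ so small that (F3) sorts $n^{\theta}$-sorted vectors in $0.02\log n$ layers.

While $\Delta>n^{\theta}$, add the sorted vectors to the current set and apply Lemma~\ref{lem:phase} with $R=200$, rounding $\Delta'$ up to a power of two. In each phase $2^{\sigma L}\geq n^{\sigma\theta/2}$, so the hypothesis holds for $\varepsilon=\sigma\theta/4$. Since $(\mu+1)(1+1/R)<4.67$, each phase uses at most $4.67$ layers per unit decrease of $\log\Delta$. The total depth is at most $4.67\log(2n)+0.02\log n$.
\end{proof}

\begin{theorem}\label{thm:main}
For all sufficiently large $n$, we have $T(n)\leq21\log n$.
\end{theorem}
\begin{proof}
Take $\varepsilon$ from Theorem~\ref{thm:few}, and apply Theorem~\ref{thm:lines} with $\varepsilon/2$. The resulting network has $n'=O(n)$ channels. Its output is determined by the number of zeros in each line, so it has at most $(n'+1)^{n^{\varepsilon/2}}\leq2^{n^{\varepsilon}}$ outputs. Theorem~\ref{thm:few} sorts all of them in $4.7\log n'$ further layers. The total depth is $20.98\log n+O(1)$.
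\end{proof}

\section{Conclusions and future work}

We have shown that $T(n)\leq21\log n$ for large $n$, and that $T(25)\geq11$ and $T(33)\geq12$. The upper bound is not explicit, and it applies only to $n$ far beyond any practical range.

We have not determined the optimal constant. It remains open whether $T(n)/\log n$ converges, and to what value. Our network pays twice for ordering the channels, once within the lines and once across them. Doing both in the same layers is a natural route to a smaller constant. For small networks, the first open case is still whether $T(18)$ is $10$ or $11$.

\begin{thebibliography}{99}\small
\bibitem{AKS} M.~Ajtai, J.~Koml\'os and E.~Szemer\'edi. Sorting in $c\log n$ parallel steps. \emph{Combinatorica} 3 (1983), 1--19.
\bibitem{Arikan} E.~Ar{\i}kan. Channel polarization: a method for constructing capacity-achieving codes for symmetric binary-input memoryless channels. \emph{IEEE Trans.\ Inform.\ Theory} 55 (2009).
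\bibitem{Batcher} K.~E.~Batcher. Sorting networks and their applications. \emph{AFIPS Spring Joint Computer Conference}, 1968, 307--314.
\bibitem{BCCSZ} D.~Bundala, M.~Codish, L.~Cruz-Filipe, P.~Schneider-Kamp and J.~Z\'avodn\'y. Optimal-depth sorting networks. \emph{J.\ Comput.\ System Sci.} 84 (2017), 185--204. arXiv:1412.5302.
\bibitem{Chvatal} V.~Chv\'atal. Lecture notes on the new AKS sorting network. Technical Report DCS-TR-294, Rutgers University, 1992.
\bibitem{EM} T.~Ehlers and M.~M\"uller. New bounds on optimal sorting networks. \emph{CiE}, 2015. arXiv:1501.06946.
\bibitem{KLMPSS} N.~Kahale, T.~Leighton, Y.~Ma, C.~G.~Plaxton, T.~Suel and E.~Szemer\'edi. Lower bounds for sorting networks. \emph{STOC}, 1995.
\bibitem{Knuth} D.~E.~Knuth. \emph{The Art of Computer Programming}, Vol.~3. Addison-Wesley, 1973.
\bibitem{LP} T.~Leighton and C.~G.~Plaxton. Hypercubic sorting networks. \emph{SIAM J.\ Comput.} 27 (1998), 1--47.
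\bibitem{MHU} M.~Mondelli, S.~H.~Hassani and R.~Urbanke. Unified scaling of polar codes: error exponent, scaling exponent, moderate deviations, and error floors. \emph{IEEE Trans.\ Inform.\ Theory} 62 (2016). arXiv:1501.02444.
\bibitem{Parberry} I.~Parberry. A computer-assisted optimal depth lower bound for nine-input sorting networks. \emph{Math.\ Systems Theory} 24 (1991).
\bibitem{Paterson} M.~S.~Paterson. Improved sorting networks with $O(\log N)$ depth. \emph{Algorithmica} 5 (1990).
\bibitem{Wang} C.~Wang. Depth-13 sorting networks for 28 channels. arXiv:2511.04107, 2025.
\bibitem{WD} H.-P.~Wang and I.~Duursma. Polar code moderate deviation: recovering the scaling exponent. Preprint, 2018.
\bibitem{Yao} A.~C.-C.~Yao. Bounds on selection networks. \emph{SIAM J.\ Comput.} 9 (1980).
\end{thebibliography}

\end{document}
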